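\documentclass[10pt]{article}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Prob}{{\mathbb P}}

\begin{document}

\title{The Fully Packed Loops of Square Ice Are Finite\\
and Occur at Every Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
An alternating sign matrix (ASM), or any configuration of square ice,
can be drawn as a system of blue and green paths. We prove that these
paths are critical in the sense of percolation. In every stationary
Gibbs measure of non-extreme slope, all of them are closed, infinitely
many surround each point, and loops of every size appear with
probability bounded below. It follows that almost all nonzero entries
of a large random ASM lie on closed loops. The model is not positively
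associated. In place of that property we use the fact that Wieland's
gyration reverses the orientation of every path.
\end{abstract}

\section{Introduction}
\label{intro}
A configuration of {\em square ice}\/ directs the edges of the square
grid so that two arrows enter each vertex and two leave it. Color an
edge blue if its arrow starts at an odd vertex and green otherwise.
Then two edges of each color meet at every vertex, and each color
breaks up into disjoint paths, known as {\em fully packed loops}. On a
finite square whose boundary edges alternate in color, these pictures
are in bijection with {\em alternating sign matrices}\/ (ASMs); see
\cite{P} for a survey.

Much is known about the way the paths of an ASM join its boundary
points. Wieland \cite{W} constructed a bijection, {\em gyration}, which
rotates this pairing. Razumov and Stroganov \cite{RS} conjectured, and
Cantini and Sportiello \cite{CS} proved, that the pairing has the same
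law as the one produced by critical bond percolation on a half-infinite
cylinder. These results do not say what the paths look like. Physicists
predict that they are critical curves, with the fractal dimension of
percolation interfaces \cite{BBNY,JK}. The first question raised by this
prediction is whether, on the infinite grid, the paths close up at all.

We prove that they do, at every slope that is not extreme. We also
prove that they only just do: each point is surrounded by infinitely
many loops, and the probability of a large loop decays no faster than
the reciprocal of its diameter. For bond percolation, finiteness and
infinite nesting are the content of Harris's theorem \cite{H}. We do not
obtain the predicted exponents or a scaling limit.

The height function of square ice is much better understood. Sheffield
\cite{S} classified its ergodic Gibbs measures of non-extreme slope. At
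slope zero it is delocalized \cite{CPST}, its variance is logarithmic
\cite{DHLRR}, and a recent preprint proves that it converges to the
Gaussian free field \cite{O}. For ASMs, the arctic curve \cite{A} and the
limit shape \cite{BO} are known. However, the blue paths are not level
lines of the height function. They are the interfaces of a field of
signs that is not positively associated, so the usual planar arguments
against an infinite interface, as in \cite{H} and \cite[Chapter 9]{S},
do not apply. Some extra input is needed, because H\"aggstr\"om and
Mester \cite{HM} have built stationary percolation processes of finite
energy in which both colors percolate. The closest results that we know
concern the loop $O(n)$ model on the hexagonal lattice, for which large
loops were found without positive association in \cite{CGHP} and
\cite{GHZ}. As in \cite{GHZ}, we condition on part of the configuration
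so that what remains is an independent percolation.

Our extra input is gyration. The squares of the grid are alternately
even and odd, and either class gives such a conditioning. The paths have
a natural orientation. Half of gyration shows that, after the first
conditioning, the green paths have the same law as the blue ones. The
other half shows that, after the second, they have the law of the blue
ones {\em traversed backwards}. Any oriented feature of the paths that is
decided at infinity must therefore be both equal and opposite for the two
colors. We show that an infinite path either has such a feature or is
frozen.

Section~\ref{colorings} defines the measures, and Section~\ref{theorem}
states the theorem. Section~\ref{gyration} adds signs to Wieland's
lemma on gyration. Section~\ref{stationarity} collects three standard
consequences of stationarity. In Section~\ref{partners} we match the
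infinite blue paths with the infinite green ones in two ways, and in
Section~\ref{proof} we compare the two matchings to prove the theorem.
Section~\ref{generalizations} describes what is left open.

\section{Colorings, ASMs, and Height Functions}
\label{colorings}
A {\em coloring}\/ makes each edge of $\Z^2$ blue or green, with two
edges of each color at every vertex. A {\em path}\/ is a connected
component of the blue or the green subgraph. It is either a {\em cycle}\/
or infinite in both directions. At a {\em straight}\/ vertex the blue
edges are collinear, and the blue path crosses the green one. At any
other vertex both paths turn, and they touch without crossing. An ASM of
order $n$ corresponds to a coloring of the edges incident to
$\{1,\dots,n\}^2$ in which the $4n$ outer edges alternate in a prescribed
way. Its nonzero entries are the straight vertices \cite{W}.

We identify a unit square with its lower left corner $(i,j)$ and give it
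the parity of $i+j$. A square $S$ is {\em flippable}\/ if its edges
alternate in color. The {\em flip}\/ $G_S$ reverses these four colors if
$S$ is flippable and does nothing otherwise.

Direct the blue edges from odd vertices to even ones and the green edges
the other way. There is then a {\em height function}\/ $h$ on the
squares, unique up to a constant, that is larger by $1$ on the left of
each arrow than on its right. The flippable squares are the local extrema
of $h$, and a flip changes one value by $2$. Two height functions $h$ and
$h'$ that differ on finitely many squares are connected by flips. Indeed,
among the squares where $h<h'$, one with the least value of $h$ is a local
minimum and may be raised; squares where $h>h'$ are treated
symmetrically.

A probability measure on colorings is {\em Gibbs}\/ if every $G_S$
preserves it. By the last paragraph, this is the usual requirement that
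the coloring be uniform given its values outside a finite set. We call
the measure {\em stationary}\/ if it is invariant under translations by
$(2\Z)^2$. In that case the ergodic theorem for cocycles \cite{BD} gives
a random {\em slope}\/ $s\in[-1,1]^2$ such that, almost surely,
$$h(S)=s\cdot S+o(|S|).$$
The measure is {\em liquid}\/ if $|s_1|<1$ and $|s_2|<1$ almost surely.
Stationary Gibbs measures exist for every such slope \cite{S}.

\begin{Lemma}
\label{liquid}
Under a stationary measure the following hold almost surely. If
$|s_1|<1$ and $|s_2|<1$, then the color of any given edge can be changed by
finitely many flips. Otherwise, no vertex is straight and every path is
infinite.
\end{Lemma}

\begin{proof}
In the first case, let the edge separate the squares $S$ and $S'$. There
is a finite set $\Lambda$ of squares, containing both, such that
$|h(T)-h(S)|\le\|T-S\|_1-2$ for $T\notin\Lambda$. Let $f$ agree with $h$
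at $S$ and outside $\Lambda$, and put $f(S')=2h(S)-h(S')$. Then $f$ is
$1$-Lipschitz and has the same parity as $h$. So
$h'(U)=\min_T(f(T)+\|U-T\|_1)$, with $T$ ranging over the domain of $f$,
is a height function extending $f$. It gives our edge the other color,
and it is connected to $h$ by flips.

In the second case, say $|s_1|=1$. The horizontal increments of $h$ are
$\pm1$, and $s_1$ is their average over a period, conditioned on the
invariant events. So they are all equal, and all vertical edges point the
same way. This excludes straight vertices. A path therefore alternates
between horizontal and vertical steps. Its vertical steps all start from
vertices of one parity, so they all go in the same direction.
\end{proof}

\section{The Theorem}
\label{theorem}
Diameters are measured in the maximum norm. A path {\em crosses}\/ a row
of consecutive squares if it uses an edge that separates two of them.

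\begin{Theorem}
Under every stationary liquid Gibbs measure:
\begin{enumerate}
\item[(a)] almost surely, every path is a cycle;
\item[(b)] almost surely, every square is surrounded by infinitely many
cycles of each color;
\item[(c)] for every integer $r\ge1$, any given row of $2r+5$ squares is
crossed by a cycle of diameter greater than $r$ with probability at least
$1/7$.
\end{enumerate}
\end{Theorem}

With Lemma~\ref{liquid}, this decides for all stationary Gibbs measures
whether the paths are finite. By (c), one of any two consecutive vertical
edges in a row lies on a cycle of diameter greater than $r$ with
probability at least $1/(14r+28)$. So the cycle through a typical edge is
finite, but its expected diameter is infinite.

For finite matrices we obtain the following.

\begin{Corollary}
For every $\epsilon>0$ and $M$ there is an $L$ with the following
property. Choose an ASM of order $n$ uniformly at random, and then one of
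its nonzero entries uniformly at random. If $n$ is large, then with
probability at least $1-\epsilon$, both paths through that entry are
cycles of length at most $L$, and at least $M$ cycles of each color
surround it.
\end{Corollary}

Thus the $2n$ paths that reach the boundary, which are the subject of
\cite{W} and \cite{CS}, meet a vanishing fraction of the nonzero entries.

\section{Gyration with Signs}
\label{gyration}
Since every vertex has even blue degree, we may give each square a sign
$\beta(S)=\pm1$ that changes exactly across the blue edges. There are two
ways to do so. We choose between them by a fair coin, and from now on we
regard $\beta$ as part of the coloring. A flip at $S$ changes $\beta(S)$
and no other sign, and the measure is still stationary and preserved by
flips. Put
$$\gamma(S)=\begin{cases}\beta(S)&\text{if $S$ is odd,}\\
-\beta(S)&\text{if $S$ is even.}\end{cases}$$
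Then $\gamma$ changes exactly across the green edges. We orient each blue
path so that the squares along its left have $\beta=+1$, and each green
path so that those along its left have $\gamma=+1$. These orientations are
not the arrows of the ice, which we no longer need.

Fix $k\in\{0,1\}$. Each edge lies in exactly one square of parity $k$, so
the flips of these squares commute. Let $G_k$ perform all of them.
Gyration is $G_0\circ G_1$.

Following \cite{W}, call a vertex {\em fixed}\/ (for $k$) if its two blue
edges lie in different squares of parity $k$. Equivalently, $\beta$
differs on the two squares of parity $1-k$ at that vertex. Flips of parity
$k$ do not change the set of fixed vertices. A straight vertex is fixed
for both values of $k$.

Let $\Gamma_k$ be the graph whose nodes are the squares of parity $k$, two
of them being joined if they share a fixed vertex. A monochromatic square
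has degree $0$ and a flippable square has degree $4$. Any other square has
degree $2$, and its two fixed corners are joined along its boundary by one
blue arc and one green arc. Each path stays within the squares of one
component of $\Gamma_k$, and we say that this component {\em carries}\/
it. The next lemma is the main lemma of \cite{W}, with the orientations
added.

\begin{Lemma}
\label{wieland}
Leave aside the boundaries of monochromatic squares of parity $k$. The
green paths of a coloring $c$ are then in bijection with the blue paths of
$G_k(c)$. Corresponding paths visit the same fixed vertices and the same
squares of parity $k$, in the same order if $k=0$ and in the opposite
order if $k=1$. A square of parity $1-k$ lies on the same side (left or
right) of both paths if $k=0$, and on opposite sides if $k=1$.
\end{Lemma}

\begin{proof}
In each square of parity $k$, the green edges of $c$ join the fixed
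corners in the same pairs as the blue edges of $G_k(c)$ do. This gives the
bijection. At a fixed vertex a path passes between the two squares of
parity $1-k$, and their signs determine its direction. These signs are not
changed by $G_k$, and on these squares $\gamma=(-1)^k\beta$. This gives
the directions. Finally, two squares of parity $1-k$ with a common vertex
lie on different sides of a path exactly when that vertex is fixed and on
the path. Any two squares of parity $1-k$ are linked by a chain of such
neighbors, so the last statement follows.
\end{proof}

Let $\F_k$ be the $\sigma$-algebra recording which squares of parity $k$
are flippable, together with the signs of all the remaining squares. It
determines $\Gamma_k$. Each flip of parity $k$ preserves both the measure
and this information. Therefore:
\begin{quote}
Given $\F_k$, the signs of the flippable squares of parity $k$ are
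independent fair coins.
\end{quote}
In particular, $G_k$ preserves the conditional measure. Moreover, by
Kolmogorov's zero-one law, a quantity that is unchanged by every single
flip of parity $k$ is almost surely constant given $\F_k$. Such a quantity
is then almost surely unchanged by $G_k$.

\section{Consequences of Stationarity}
\label{stationarity}
From now on the measure is stationary and Gibbs. There are only countably
many finite sequences of flips, and each preserves the measure. So any
almost sure property holds almost surely for all colorings obtained from
ours by finitely many flips. We use this without further comment.

When paths touch without crossing, we round their corners slightly to make
them disjoint. A family of disjoint infinite paths cuts the plane into
{\em regions}. The regions are the nodes of a tree whose edges are the
paths.

\begin{Lemma}
\label{standard}
The following hold almost surely.
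\begin{enumerate}
\item[(i)] A translation-invariant random variable is unchanged by flips.
\item[(ii)] If a translation-equivariant rule assigns a finite set of
vertices to each infinite blue path, then all these sets are empty.
\item[(iii)] If a translation-equivariant rule selects a family of
mutually noncrossing infinite paths, then no region borders more than two
of them. Hence, of any three of the paths, one separates the other two.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), let $A$ be an invariant event. The probability that $G_S$ changes
whether $A$ occurs is unaffected by translating $S$ by $(2\Z)^2$. It tends
to $0$ as $S\to\infty$, as we see by approximating $A$ by events that
depend on finitely many signs. So it is $0$.

Part (ii) is an instance of the mass transport principle \cite{BLPS}. Let
each vertex on a path with a nonempty set send a unit of mass to that set,
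divided equally. No vertex sends more than $1$, and a vertex that receives
anything receives an infinite amount. The expected amounts sent and
received in a period are equal, so nothing is sent.

For (iii), join two squares with a common edge or vertex if the segment
between their centers meets no path of the family. The components of this
stationary graph correspond to the regions. If a region borders three
paths, then a tripod inside it with a foot on each path cuts it into three
unbounded parts. So removing finitely many squares from its component
leaves at least three infinite pieces. By the counting argument of Burton
and Keane \cite{BK}, a stationary graph on $\Z^2$ with edges of bounded
length almost surely has no such component. (This part of their argument
uses no finite energy; see also \cite{BLPS}.)
\end{proof}

\section{The Bijections of Infinite Paths}
\label{partners}
The two blue edges of a flippable square $S$ are traversed in opposite
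directions, because $S$ is on the same side of both. So a flip has one of
three effects. If the two edges lie on the same path, it splits off a
cycle. If they lie on different paths, at least one of them a cycle, it
merges the two. If they lie on two different infinite paths, it exchanges
their tails. We first rule out the third case.

\begin{Lemma}
\label{notails}
Almost surely, no flippable square has its two blue edges on different
infinite paths. The same is true for green.
\end{Lemma}

\begin{proof}
Consider the regions cut out by the infinite blue paths. Call a region a
{\em leaf}\/ if it borders exactly one path. By Lemma~\ref{standard}(iii)
there are at most two leaves. The squares of a region that lie along its
boundary are surrounded by no blue cycle, so $\beta$ takes the same value
on all of them. Call this value the sign of the region.

Suppose that $S$ has its blue edges on two infinite paths. Its region
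borders these two paths and no others. Flipping $S$ cuts this region into
two leaves of the same sign, and it merges the two neighboring regions,
which have the opposite sign. So the number of leaves of one sign increases
by $2$. This number is finite and translation invariant, which contradicts
Lemma~\ref{standard}(i). For green we use $\gamma$ in place of $\beta$.
\end{proof}

Thus an infinite path keeps its identity under a flip. It may absorb or
emit a cycle, but it keeps both tails, and only finitely many squares pass
from one of its sides to the other.

\begin{Lemma}
\label{bijection}
Almost surely, for each $k$, every component of $\Gamma_k$ carries either
no infinite path or exactly one of each color.
\end{Lemma}

\begin{proof}
Suppose that a component carries two infinite blue paths. Since it is
connected, it carries distinct blue paths $p_0,\dots,p_m$, with $m\ge1$,
such that only $p_0$ and $p_m$ are infinite and such that $p_{i-1}$ and
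$p_i$ share a node $S_i$. Each $S_i$ has degree $4$ and so is flippable.
Flipping $S_1,\dots,S_{m-1}$ merges the cycles into $p_0$, after which
$S_m$ contradicts Lemma~\ref{notails}. The same applies to green.

Now condition on $\F_k$ and fix a component. Whether it carries an
infinite blue path is unchanged by single flips of parity $k$, and hence
almost surely by $G_k$. By Lemma~\ref{wieland}, it carries an infinite
blue path in $G_k(c)$ exactly when it carries an infinite green path in
$c$.
\end{proof}

Each infinite blue path $b$ therefore has two green {\em partners}: the
infinite green path $g_0$ in its component of $\Gamma_0$, and the infinite
green path $g_1$ in its component of $\Gamma_1$.

\section{Proof of the Theorem}
\label{proof}
Let $N$ be the number of infinite blue paths, which may be infinite. It is
invariant under translations and flips, so we may condition on its value.
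To prove (a), we exclude first $N\ge2$ and then $N=1$.

\paragraph{Several infinite paths.}
Suppose that $N\ge2$, and take two infinite blue paths $b$ and $b'$. For a
given $k$, let $C$ and $C'$ be the components of $\Gamma_k$ that carry
them. These are distinct by Lemma~\ref{bijection}. A path carried by $C$
avoids the fixed vertices of $C'$. So the squares of $C'$, the other
squares at its fixed vertices, and the path $b'$ all lie on one side of it.

Condition on $\F_k$. There are only countably many pairs of components, so
we may treat $C$ and $C'$ as given. Whether $C'$ is on the left or the right
of the infinite blue path of $C$ is unchanged by single flips, since $C'$
is infinite. It is therefore almost surely unchanged by $G_k$. By
Lemma~\ref{wieland}, $b'$ lies on the same side of $g_0$ as it does of $b$,
and on the opposite side of $g_1$. Hence
$$g_0\ne g_1.$$
This holds for every infinite blue path. If an infinite blue path crossed
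an infinite green one, the crossing vertex would be fixed for both values
of $k$, and the green path would be both partners. So no two infinite paths
cross, and Lemma~\ref{standard}(iii) applies to the family of all of them.

Fix $k$ again and write $g=g_k$. The path $b'$ does not separate $b$ from
$g$, because all of $C$ lies on one side of it. So one of $b$ and $g$
separates the other from $b'$. Let $V_b$ be the set of squares of parity
$1-k$ that $b$ separates from $C'$, and define $V_g$ similarly. We have
shown that one of these sets contains the other. Thus the events
$$\{V_b\setminus V_g\text{ is infinite}\}\qquad\text{and}\qquad
\{V_g\setminus V_b\text{ is infinite}\}$$
are disjoint. Given $\F_k$, each has probability $0$ or $1$, and $G_k$
exchanges them. So both have probability $0$.

A fixed vertex lying on exactly one of $b$ and $g$ is a corner of a square
in exactly one of $V_b$ and $V_g$. There are thus finitely many such
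vertices, and by Lemma~\ref{standard}(ii) there are none. Almost surely,
every infinite blue path visits the same fixed vertices as its partner
$g_k$.

Now suppose that $b$ contains an edge of a flippable square $S$ of parity
$k$. If it contains both blue edges of $S$, flip $S$; so we may assume that
it contains just one. Then $b$ visits the two ends of this edge and neither
of the other corners of $S$. The partner visits these two ends as well, so
it uses the green edges of $S$ and visits all four corners. This is a
contradiction.

So no infinite blue path has an edge on a flippable square of either
parity, and this remains true after any finite sequence of flips. The edges
of $b$ can then never be recolored. Since the measure is liquid, this
contradicts Lemma~\ref{liquid}.

\paragraph{One infinite path.}
Suppose that $N=1$, and let $b$ and $g$ be the infinite paths. There is now
no other path against which to measure their directions, so we use two
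distant boxes.

Let $X=[-m,m]^2$ and $X^+=[-m-2,m+2]^2$. Let $Y$ and $Y^+$ be their
translates by a long vector in $(2\Z)^2$. For an oriented infinite path
$p$, put $\tau(p)=+1$ if $p$ meets both $X$ and $Y$ and all its visits to
$X^+$ precede all its visits to $Y^+$. Put $\tau(p)=-1$ if this holds for
the reverse of $p$, and $\tau(p)=0$ otherwise.

Given $\epsilon>0$, we can arrange that
\begin{equation}
\label{rare}
\Prob(\tau(b)=0)\le\epsilon\qquad\text{and}\qquad
\Prob(\tau(g)=0)\le\epsilon.
\end{equation}
First take $m$ so large that both paths are very likely to meet $X$. The
part of each path between its first and last visits to $X^+$ is finite, so
it very likely lies within some fixed distance $D$ of $X^+$. By
stationarity the same statements hold for $Y$. It is enough to put $Y^+$
at distance more than $2D$ from $X^+$.

Call a flip a {\em raise}\/ if it changes $\beta(S)$ from $-1$ to $+1$. A
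raise can only enlarge the left side of $b$. Indeed, if it changes $b$ to
$\tilde b$, then $S$ is on the right of $b$ and on the left of $\tilde b$.
Any other square that changes sides is inside the cycle that is absorbed or
emitted. An absorbed cycle borders $S$ and is disjoint from $b$, so its
interior is on the right of $b$. Similarly, the interior of an emitted
cycle is on the left of $\tilde b$.

Next we claim that if finitely many raises turn $b$ into $\tilde b$, then
\begin{equation}
\label{order}
\tau(b)\,\tau(\tilde b)\ne-1.
\end{equation}
Suppose that both factors are nonzero. Push $b$ slightly to its left and
$\tilde b$ slightly to its right. They become disjoint, and they are the
two sides of a strip, along which they run in the same direction. Enlarge
$X$ and $Y$ by one unit. Each enlarged box is connected and meets both
sides, so it contains an arc that crosses the strip. Two disjoint arcs
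crossing a strip meet its two sides in the same order. Hence
$\tau(b)=\tau(\tilde b)$, which proves the claim.

Condition on $\F_k$, and let $q_+$, $q_-$, and $q_0$ be the conditional
probabilities of the three values of $\tau(b)$. Let $A_\pm$ be the set of
colorings that can be reached by finitely many raises of parity $k$
(possibly none) from a coloring with $\tau(b)=\pm1$. By (\ref{order}),
$\tau(b)=0$ on $A_+\cap A_-$. Harris's inequality \cite{H} says that
increasing functions of independent coins are positively correlated. It
applies to $A_+$ and $A_-$, because their conditional probabilities given
finitely many coins are increasing and converge to their indicators.
Therefore
$$q_+q_-\le\Prob(A_+\mid\F_k)\,\Prob(A_-\mid\F_k)
\le\Prob(A_+\cap A_-\mid\F_k)\le q_0.$$
So $\min(q_+,q_-)\le\sqrt{q_0}$. Let $t_k$ be the more likely of the two
signs, which is a function of $\F_k$. Averaging and using (\ref{rare}), we
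get
$$\Prob(\tau(b)\ne t_k)\le\epsilon+\sqrt\epsilon.$$

The map $G_k$ preserves the measure and $t_k$, so the same bound holds for
the infinite blue path $b_k$ of $G_k(c)$. By Lemma~\ref{wieland}, $b_k$ and
$g$ visit the same squares of parity $k$, in the same order if $k=0$ and in
the opposite order if $k=1$. A square that meets $X$ lies in $X^+$, and
similarly for $Y$. So $\tau(g)=(-1)^k\tau(b_k)$ whenever both are nonzero.
Outside an event of probability $3\epsilon+2\sqrt\epsilon$ we therefore
have
$$\tau(g)=(-1)^k\tau(b)\ne0.$$
For small $\epsilon$ this cannot be true for both $k=0$ and $k=1$. This
proves (a).

\paragraph{Nesting.}
All paths are now cycles. Let $\nu(T)$ be the number of blue cycles around
a square $T$. Across a blue edge, $\nu$ changes by one and $\beta$ changes
sign; across a green edge, neither changes. So either $\nu$ is infinite
everywhere, and we put $B=0$, or the number
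$$B=\beta(T)\,(-1)^{\nu(T)}$$
does not depend on $T$. Define $B'$ in the same way from $\gamma$ and the
green cycles.

A flip affects at most two blue cycles, and we may compute $B$ at a square
far from them. So $B$ is unchanged by single flips, and $B(G_k(c))=B(c)$
almost surely. On the other hand, computing at a square of parity $1-k$
and using Lemma~\ref{wieland} gives $B'(c)=(-1)^kB(G_k(c))$. Thus $B'=B$
and $B'=-B$, so both vanish. This proves (b).

\paragraph{Large cycles.}
For (c) we repeat the last argument on a single scale. Let $E$ be the event
that every path crossing the row has diameter at most $r$, and let
$q=1-\Prob(E)$. For a square $T$ of the row, define $B_T$ and $B'_T$ by the
formulas above, but counting only cycles of diameter at most $r$. On $E$,
each of them is constant along the row.

Let $U$ and $U'$ be the squares at the ends of the row. The variable $B_U$
depends only on the signs within distance $r+1$ of $U$, and similarly for
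$U'$. So $B_U$ and $B_{U'}$ are independent given $\F_k$. If $t_k$ is the
more likely value of $B_U$ given $\F_k$, it follows that
$$\Prob(B_U\ne t_k)\le\Prob(B_U\ne B_{U'})\le q.$$
Hence $B_U(G_k(c))=B_U(c)$ outside an event of probability $2q$.

Suppose that $c$ and $G_k(c)$ both belong to $E$, and let $T$ be a square
of the row with parity $1-k$. Lemma~\ref{wieland} matches the green cycles
around $T$ in $c$ with the blue cycles around $T$ in $G_k(c)$, changing
diameters by at most $2$. A cycle around $T$ of diameter at most $r+2$
cannot surround the whole row. It therefore crosses the row and has
diameter at most $r$. So the cycles that we count are matched with each
other, and $B'_T(c)=(-1)^kB_T(G_k(c))$.

Now discard the event $c\notin E$ and, for each $k$, the events
$G_k(c)\notin E$ and $B_U(G_k(c))\ne B_U(c)$. Their total probability is at
most $7q$. On what remains, $B'_U=B_U$ and $B'_U=-B_U$, which is
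impossible. So $q\ge1/7$, and by (a) the large path is a cycle.
\hfill\qedsymbol

\begin{proof}[Proof of the Corollary]
Translate a uniformly random ASM of order $n$ so that a uniformly random
point of $(2\Z)^2\cap[1,n]^2$ moves to the origin. Any subsequential local
limit of this coloring is stationary. It is also Gibbs, because flips of
interior squares permute the ASMs. Conditioning it on a non-extreme slope,
when that has positive probability, gives a measure to which the theorem
applies. By Lemma~\ref{liquid}, there are no straight vertices when the
slope is extreme.

Call a straight vertex {\em $L$-good}\/ if both paths through it are cycles
of length at most $L$ and it is surrounded by $M$ cycles of each color of
length at most $L$. Call it {\em $L$-bad}\/ otherwise. These are local
events. In each limit, the density of $L$-bad vertices decreases to $0$ as
$L\to\infty$, by (a) and (b). The set of limits is compact, so this
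convergence is uniform by Dini's theorem. Hence
$$\lim_{L\to\infty}\limsup_{n\to\infty}\,
n^{-2}\,{\mathbb E}\,\#\{\text{$L$-bad vertices}\}=0.$$

It remains to see that there are enough nonzero entries. The number of ASMs
is $\prod_{i=0}^{n-1}\frac{(3i+1)!}{(n+i)!}$ \cite{Z,K}, which is
$(3\sqrt3/4)^{n^2+o(n^2)}$. An ASM is determined by the positions of its
nonzero entries, so at most $\sum_{j\le\delta n^2}\binom{n^2}{j}$ ASMs have
$\delta n^2$ or fewer of them. For a small fixed $\delta>0$ this is a
vanishing fraction of the total. The chosen entry is therefore $L$-bad with
probability at most
$\delta^{-1}n^{-2}\,{\mathbb E}\,\#\{\text{$L$-bad vertices}\}+o(1)$, which
is less than $\epsilon$ for a suitable $L$ and all large $n$.
\end{proof}

\section{Generalizations and Conjectures}
\label{generalizations}
The proof of (c) used neither stationarity nor the slope until its last
line. With ``path'' in place of ``cycle,'' it holds for the uniform
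coloring of a box with any boundary conditions, provided that the row is at
distance more than $r+3$ from the boundary. In particular, every
macroscopic window of a random ASM meets a macroscopic path with
probability at least $1/7$. Likewise, our bound on the number of $L$-bad
vertices holds for any boundary conditions, and on the torus of even side.

Outside the arctic curve of \cite{A}, a large ASM vanishes and its paths
are staircases that run to the boundary. These four corners make up a
fraction $2-\pi/\sqrt3$ of the square. If the local limits taken from
inside the curve are liquid, as the limit shape of \cite{BO} and the large
deviation principle of \cite{S} indicate, then the theorem shows that
closed loops use a fraction $\pi/\sqrt3-1\approx0.814$ of the edges. We
have not verified that hypothesis here.

Our proof of (a) gives no rate. The probability that a given edge lies on a
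cycle of diameter greater than $r$ is predicted to be $r^{-1/4+o(1)}$
\cite{JK}, and we have shown only that it tends to $0$ and that, for a
typical edge, it is at least of order $1/r$. The next step would be to show
that an annulus of fixed shape contains a surrounding cycle with
probability bounded below, independently of its size. The obstacle is the
possibility of many long parallel paths. Gyration alone cannot rule these
out with a universal constant, since they do occur, on large but finite
scales, when the slope is nearly extreme.

We expect that in every ergodic liquid Gibbs measure the loops of each
color converge, after a linear change of coordinates, to the conformal loop
ensemble of critical percolation, and that the two colors become
independent in the limit.

\end{document}
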